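\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{mthm}{Main Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Serre's Problem for Quantum Polynomial Rings and Lie Algebroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\U$ be the enveloping algebra of a locally free Lie algebroid with solvable isotropy on a smooth complex affine variety $X$, and let $Y$ be the variety of one-dimensional representations of $\U$. We classify the projective $\U$-modules of rank at least two by three commutative invariants: a class in $K_0(X)$, a vector bundle on $Y$, and an element of a quotient of $K_1(Y)$. All compatible values occur, in rank one as well, and projective ideals with equal invariants lie in a family over the affine line. The third invariant shows that the Quillen--Suslin theorem fails in every rank for noetherian Koszul Artin--Schelter regular domains, even for those which are finite over their centers.
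\end{abstract}

\maketitle

\section{Introduction}

We begin with a concrete answer to the non-commutative form of Serre's problem, and then state the classification theorem which lies behind it. Everything is over $\CC$. Modules are finitely generated, ungraded left modules unless we say otherwise.

\subsection{Main Theorem: Quantum Polynomial Rings.}

Projective modules over a polynomial ring are free, by the theorem of Quillen and Suslin \cite{Q2,Su}. Without commutativity this fails in rank one. Stafford \cite{S3} constructed non-free, stably free one-sided ideals in Weyl algebras, in non-abelian enveloping algebras and in many Ore extensions; see also \cite{IW}. In higher rank the known results point the other way. Projective modules of rank at least two are free over Weyl algebras \cite{S1} and over skew polynomial rings with generic parameters \cite{Ar}.

By a \textbf{quantum polynomial ring} we mean a noetherian Koszul Artin--Schelter regular domain with the Hilbert series of a polynomial ring. These are the coordinate rings of non-commutative projective spaces. Their projective modules are all stably free, and the results above suggest that rank one might be the only exception to freeness. This is not so.

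\begin{mthm}[Serre's Problem for Quantum Polynomial Rings]
Let $r\geq2$, let $\zeta$ be a root of unity of order $m\geq 2r+1$, and let $A$ be either of the algebras
\[
\frac{\CC[x_1,\dots,x_{2r+1}]\langle y,\theta\rangle}{(\theta y-y\theta-\sum x_i^2)},
\qquad
\frac{\CC[x_1,\dots,x_{2r-1}]\langle u,v\rangle}{(uv-\zeta vu-\sum x_i^2)},
\]
with the $x_i$ central. For every $s$ with $1\leq s\leq r$, there are uncountably many pairwise non-isomorphic stably free $A$-modules of rank $s$.
\end{mthm}

Both algebras are graded Ore extensions of a polynomial ring by one variable of degree one, so they are quantum polynomial rings. The second is a finite module over its center. The first is the enveloping algebra of the Lie algebroid spanned by the vector field $(\sum x_i^2)\partial_y$, and we now describe what happens for Lie algebroids in general.

\subsection{Main Theorem: Lie Algebroids.}

Let $L$ be a locally free Lie algebroid of finite rank on a smooth irreducible affine variety $X$, with anchor $\tau$ and enveloping algebra $\U$. The \textbf{isotropy algebra} at $x\in X$ is the Lie algebra $\mathfrak{g}_x=\ker(\tau_x:L_x\to T_xX)$. \emph{We assume throughout that every $\mathfrak{g}_x$ is solvable.} This holds for ordinary and logarithmic differential operators, for regular foliations, for actions of solvable Lie algebras, and for every Lie algebroid of rank at most two.

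When $X$ is a curve and $\U$ is its ring of differential operators, Berest and Wilson \cite{BW} (for the line) and Ben-Zvi and Nevins \cite{BZN} described the ideal classes by means of non-commutative projective geometry. Muller \cite{Mu} extended their main tool, the Beilinson equivalence, to all Lie algebroids. That equivalence turns modules over the Rees algebra of $\U$ into coherent data on $X$. Our aim is to describe the projective $\U$-modules themselves, up to isomorphism, by commutative data.

Let $J_0$ be the intersection of the kernels of all homomorphisms $\U\to\CC$, and let $Y=Spec(\U/J_0)$. The points of $Y$ are the pairs $(x,\chi)$ where $\tau_x=0$ and $\chi$ is a character of $\mathfrak{g}_x$. The variety $Y$ may be empty, reducible or singular.

We have $K_i(\U)=K_i(X)$, so a projective module $P$ has a class $\xi\in K_0(X)$. It also determines a vector bundle $E=P/J_0P$ on $Y$. Let $\mathcal{M}(\xi,E)$ be the set of isomorphism classes of projective modules with these two invariants. Any two members $P',P$ of this set have a \textbf{difference class} (Subsection \ref{ss:delta})
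\[
\delta(P',P)\in G(E):=\coker\big(K_1(X)\times Aut(E)\to K_1(Y)\big).
\]

\begin{mthm}[Serre's Problem for Lie Algebroids]
Let $\xi\in K_0(X)$ have rank $r\geq1$, and let $E$ be a vector bundle on $Y$ whose class in $K_0(Y)$ is the pullback of $\xi$.
\begin{enumerate}
\item The set $\mathcal{M}(\xi,E)$ is non-empty, and for each member $P$ the map $\delta(-,P):\mathcal{M}(\xi,E)\to G(E)$ is surjective.
\item If $r\geq2$, this map is bijective.
\item If $r=1$ and $\delta(P',P)=0$, then $P$ and $P'$ are the fibers at $t=0$ and $t=1$ of a projective $\U[t]$-module.
\end{enumerate}
\end{mthm}

The bound $r\geq2$ does not depend on the dimension of $X$ or $Y$, and the ideal classes of the first Weyl algebra show that it is sharp.

The proof rests on two statements relative to $J_0$. The first lifts surjections from $Y$ to $\U$, and the second lifts isomorphisms. Their closest predecessors concern simple rings, where $Y$ is empty. Stafford \cite{S1} proved splitting and cancellation in rank at least two for Weyl algebras, and Coutinho and Holland \cite{CH} obtained analogs for differential operators on $X$ with three in place of two. Recently Albert, Moser and Philipp \cite{AMP} proved that torsion modules over Weyl algebras are cyclic, and reported an extension to differential operators on $X$. Theorem \ref{thm:gen} below is a relative and simultaneous statement of that kind, with a different proof. The invariants $E$ and $\delta$ have no counterpart over a simple ring.

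We also borrow some older ideas. The work with all prime ideals at once is in the spirit of \cite{S2}, Lemma \ref{lem:thin} comes from Jategaonkar's second layer theory \cite{Ja}, and the passage from transitivity to cancellation imitates the theory of lattices over orders \cite{Sw}. The examples use the computation of the $K$-theory of cones by Corti\~nas, Haesemeyer, Walker and Weibel \cite{CHWW}.

\subsection{Outline of the Paper.}

Section 2 collects the facts we need and defines $\delta$. Section 3 shows that a general map between projective modules has a cokernel which is invisible at the non-commutative primes. Section 4 shows how to generate such cokernels. Section 5 proves the classification. Section 6 gives examples and proves the first Main Theorem. Appendix A establishes the required properties of prime ideals.

\section{Preliminaries.}

\subsection{Notation for Modules.}

The dual $P^*=Hom(P,\U)$ is a right module. For $\phi\in P^*$ and an element $c$ of a module $C$, we write $\phi c:P\to C$ for the map $x\mapsto\phi(x)c$. If $P$ is projective, every map $P\to C$ is a finite sum of these. For $p\in P$, put $p^\perp=\{\psi\in P^*:\psi(p)=0\}$.

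\subsection{Lie Algebroid Basics.}\label{ss:basics}

The order filtration has $gr\,\U=Sym_XL$. Hence $\U$ is a finitely generated noetherian domain of Gelfand--Kirillov dimension $d=\dim X+\rk L$. The ring $\U[t_1,\dots,t_k]$ is of the same kind, over $X\times\mathbb{A}^k$.

We use Quillen's theorem \cite[\S6, Theorem 7]{Q1} in this form: if a positively filtered ring $A$ has $gr\,A$ noetherian of finite global dimension and flat over the regular noetherian ring $F_0A$, then $K_i(F_0A)\simeq K_i(A)$. In particular $K_i(X)\simeq K_i(\U)$.

Let $\dim M$ be the dimension of the support of $gr\,M$ for a good filtration, with $\dim0=-1$. If $\dim M\leq\alpha$, let $e_\alpha(M)$ be the sum of the lengths of $gr\,M$ along the $\alpha$-dimensional components of its support. It is additive in exact sequences, and it vanishes exactly when $\dim M<\alpha$. For a two-sided ideal $I$, the module $gr(I\otimes_\U M)$ is a quotient of $gr\,I\otimes_{gr\,\U}gr\,M$, so
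\begin{equation}\label{eq:ideal}
\dim(I\otimes_\U M)\leq\dim M .
\end{equation}

The next three facts are proved in Appendix A. They hold on both sides.
\begin{itemize}
\item[(P1)] For every prime $\p$, the ring $\U/\p$ is a domain. We write $Q_\p$ for its division ring of fractions and $Z_\p$ for the center of $Q_\p$.
\item[(P2)] If a module has prime annihilator $\q$, and has an essential submodule isomorphic to a non-zero left ideal of $\U/\p$ with $\p$ prime, then $\p=\q$.
\item[(P3)] The field $Z_\p$ has transcendence degree at most $d$. A non-central element of $\U/\p$ is transcendental over $Z_\p$. If $\fP$ is a prime of $\U[t_1,\dots,t_k]$ lying over $\p$, then $Q_\fP$ is the ring of fractions of $Q_\p\otimes_{Z_\p}Z'$, where $Z'$ is the field generated by $Z_\p$ and the images of the $t_i$.
\end{itemize}
Put $M(\p)=Q_\p\otimes_\U M$. For projective $P$, the dimension of $P(\p)$ is the rank of $[P]\in K_0(X)$, whatever $\p$ is. We denote it by $\rk P$.

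\subsection{The Difference Class.}\label{ss:delta}

Let $A\to\overline{A}$ be any surjection of rings, and let a bar denote reduction. Suppose $P$ and $P'$ are projective, $[P]=[P']$ in $K_0(A)$, and $\overline{P}\simeq\overline{P'}$. Choose a projective module $W$ and isomorphisms
\[
\Phi:P'\oplus W\to P\oplus W,\qquad\varphi:\overline{P'}\to\overline{P}.
\]
The automorphism $\overline{\Phi}\circ(\varphi\oplus1)^{-1}$ has a class in $K_1(\overline{A})$. Changing $\varphi$ moves this class by the image of $Aut(\overline{P})$. Two choices of $(W,\Phi)$ can be compared on a common $W$, where they differ by an automorphism of a projective $A$-module. So we get a well-defined element
\[
\delta(P',P)\in\coker\big(K_1(A)\times Aut(\overline{P})\to K_1(\overline{A})\big),
\]
and $\delta(P'',P)=\delta(P'',P')+\delta(P',P)$.

\begin{lemma}\label{lem:delta}
\begin{enumerate}
\item If $\delta(P',P)=0$, the choices can be made so that $\overline{\Phi}=\varphi\oplus1$.
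\item Suppose that, for all $n$, every surjection $P\oplus A^n\to\overline{A}{}^n$ lifts to a surjection onto $A^n$. Then $\delta(-,P)$ takes every value.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) After changing $\varphi$, enlarging $W$ and changing $\Phi$, the class in $K_1(\overline{A})$ is zero. Enlarge $W$ further, so that $P\oplus W$ is free and $\overline{\Phi}(\varphi\oplus1)^{-1}$ is a product of elementary matrices. This product lifts to an automorphism of $P\oplus W$. Compose $\Phi$ with its inverse.

(2) Let $\gamma\in GL_n(\overline{A})$. Lift $\gamma\circ pr_2$ to a surjection $v:P\oplus A^n\to A^n$, and put $P'=\ker v$. Then $\overline{P'}=\overline{P}$. A splitting of $v$ gives an isomorphism $\Phi$ whose reduction is triangular with diagonal $(1,\gamma^{-1})$. Thus $\delta(P',P)=-[\gamma]$.
\end{proof}

\section{Thin Modules and General Position.}

From here through Subsection \ref{ss:cancel}, fix an ideal $J=zJ_0\neq0$, where $z\in\U$ is central. The main case is $z=1$. Let $\Pi$ be the set of primes which do not contain $J$. By the Nullstellensatz, $\p\in\Pi$ exactly when $z\notin\p$ and $\U/\p$ is not commutative. Note that $0\in\Pi$. The results of this section also hold for right modules, with the same proofs.

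\subsection{Thin Modules.}

Call $M$ \textbf{thin} if $M(\p)=0$ for all $\p\in\Pi$. Call an element of a module, or a map of modules, \textbf{nowhere zero} if it stays non-zero after applying $Q_\p\otimes_\U-$, for every $\p\in\Pi$. Thus $\phi:N\to\U$ is nowhere zero exactly when its cokernel is thin.

Quotients and extensions of thin modules are thin. The same is true of submodules, although $Q_\p$ is not flat over $\U$.

\begin{lemma}\label{lem:thin}
A submodule of a thin module is thin.
\end{lemma}
\begin{proof}
We first show that $IM$ is thin when $M$ is thin and $I$ is a two-sided ideal. Fix $\p\in\Pi$. The $(Q_\p,\U)$-bimodule $I(\p)$ is finite-dimensional on the left, so it has a composition series. It suffices to show that $W\otimes_\U M=0$ for each factor $W$.

The right annihilator $\q$ of $W$ is prime. The elements of $W$ which are torsion over $\U/\q$ form a sub-bimodule. It is not all of $W$, since otherwise one non-zero element of $\U/\q$ would kill a left basis, and hence $W$. So non-zero elements of $\U/\q$ act injectively, hence bijectively, and $W$ is a right $Q_\q$-module. Therefore $W\otimes_\U M=W\otimes_{Q_\q}M(\q)$, and it remains to see that $\q\in\Pi$.

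The element $z$ acts in the same way on both sides of $W$, so $z\notin\q$. Intersecting the composition series with the image of $I$ and clearing denominators, we find in $W$ a non-zero subquotient $I'$ of the bimodule $I$. It is finitely generated on the right, so $\U/\p$ embeds in $End(I'\otimes Q_\q)$, a matrix ring over $Q_\q$. If $Q_\q$ were commutative, $Q_\p$ would be finite over its center by Posner's theorem, and then commutative by (P3). Hence $\q\in\Pi$.

Now suppose that $M$ is thin, $N\subset M$, and $N(\p)\neq0$ for some $\p\in\Pi$. Then $N$ maps onto a non-zero left ideal of $\U/\p$. Replacing $M$ by a quotient, we may assume that $N$ is this left ideal and is essential in $M$. Among the non-zero thin submodules of $M$, choose $M'$ with maximal annihilator $\q$. Every $IM'$ is thin, so maximality makes $\q$ prime. By (P2), applied to $N\cap M'\subset M'$, we have $\q=\p$. But then $M'$ is a torsion $\U/\p$-module containing the non-zero torsion-free module $N\cap M'$, which is absurd.
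\end{proof}

\subsection{General Position.}

In a commutative ring, a general section avoids a family of primes only if the rank exceeds the dimension of the family. Here the infinite dimension of $Q_\p$ over its center takes the place of large rank.

\begin{lemma}\label{lem:gp}
Let $f_1,\dots,f_l:P\to M$ be maps of projective modules with $\rk P\geq\rk M$. Let $N\subset M$ be a submodule such that each $M/(f_iP+N)$ is thin. Then there is a map $h:P\to JN$ such that each $\coker(f_i+h)$ is thin.
\end{lemma}
\begin{proof}
Choose finitely many generators $\phi_a$ of $P^*$, generators $n_b$ of $JN$, and algebra generators $u_c$ of $\U$. Let $h_1,\dots,h_k$ be the maps $\phi_au_c^jn_b$ with $0\leq j\leq d$. We show that $h=\sum\lambda_ih_i$ works for all $\lambda$ in a dense open subset of $\CC^k$. It is therefore enough to treat a single map $f$.

Let $\mathcal{C}$ be the cokernel of $f_t=f+\sum t_ih_i$ over $\U[t]=\U[t_1,\dots,t_k]$. Call a prime $\fP$ of $\U[t]$ \emph{bad} if $J\not\subset\fP$ and $\mathcal{C}(\fP)\neq0$. If $\lambda$ fails at $\p\in\Pi$, then $(\p,t-\lambda)$ is bad.

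Suppose the failing $\lambda$ are Zariski dense. Then the intersection of all bad primes meets $\CC[t]$ in zero, and so does one of the finitely many primes $\fP$ minimal over it. This $\fP$ is the intersection of the bad primes containing it, so $J\not\subset\fP$. If $\mathcal{C}(\fP)$ were zero, the generators of $\mathcal{C}/\fP\mathcal{C}$ would be killed by elements $s_1,\dots,s_n\notin\fP$. Some bad prime $\fP'\supset\fP$ would miss $s_1\cdots s_n$, giving $\mathcal{C}(\fP')=0$. Hence $\fP$ is itself bad.

Put $\p=\fP\cap\U\in\Pi$, and let $Z'$ be as in (P3). The $t_i\in Z'$ are algebraically independent over $\CC$, so $Z'$ has transcendence degree at least $k-d$ over $Z_\p$. As $\partial$ runs over the derivations of $Z'/Z_\p$, the vectors $(\partial t_1,\dots,\partial t_k)$ therefore fill a subspace of codimension at most $d$ in $(Z')^k$. Each $\partial$ extends to a derivation of $Q_\fP$ killing $Q_\p$, and so acts on $Q_\fP\otimes_\U P$ and $Q_\fP\otimes_\U M$.

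The map $f_t$ between these spaces is not surjective. Since $\rk P\geq\rk M$, it is not injective either. Choose a vector $w\neq0$ in its kernel and a functional $\mu\neq0$ killing its image. Differentiating $f_t(w)=0$ and applying $\mu$ gives
\[
\sum_i(\partial t_i)\,\mu(h_iw)=0 .
\]
So the elements $\mu(h_iw)\in Q_\fP$ span a $Z'$-space of dimension at most $d$.

These elements are the products $\phi_a(w)\,u_c^j\,\mu(n_b)$. Some $\phi_a(w)$ is non-zero. Some $\mu(n_b)$ is non-zero as well: otherwise $\mu$ would kill $JN$, hence $N$ and $fP$, although $M/(fP+N)$ is thin. Finally, some $u_c$ is not central modulo $\p$, and then $1,u_c,\dots,u_c^d$ are independent over $Z'$ by (P3). This gives $d+1$ independent products, a contradiction.
\end{proof}

\begin{coro}\label{cor:ker}
Let $P$ be projective and $\p\in\Pi$. If $\phi\in P^*$ is nowhere zero, then $\ker\phi$ spans the kernel of $\phi$ on $P(\p)$. If $p\in P$ is nowhere zero, then the common kernel of $p^\perp$ on $P(\p)$ is the line through $p$.
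\end{coro}
\begin{proof}
Put $\mathfrak{a}=\phi(P)$. Lemma \ref{lem:gp}, applied to the zero map $\U\to\U$ with $N=\mathfrak{a}$, gives a nowhere zero $x\in\mathfrak{a}$. By Lemma \ref{lem:thin}, $\mathfrak{a}/\U x$ is thin, so $\mathfrak{a}(\p)$ has dimension at most one. The first claim now follows from the exact sequence $(\ker\phi)(\p)\to P(\p)\to\mathfrak{a}(\p)\to0$. The second is the first, applied to the right module $P^*$ and evaluation at $p$.
\end{proof}

\section{Generating Negligible Modules.}

Call $C$ \textbf{negligible} if it is thin and $JC=C$. This section shows that a map into a negligible module can be perturbed to a surjection. The cokernel is shrunk one dimension at a time, by moving in pencils.

\subsection{Pencils of Maps.}

On an affine variety, the general member of a pencil can have a larger cokernel than a special member, because part of the support may escape to infinity. The hypothesis of the next lemma prevents this. The proof is a form of Kronecker's analysis of matrix pencils.

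\begin{lemma}\label{lem:pencil}
Let $\alpha\geq0$, and let $f,h:N\to C$ be maps such that $\coker f$ and $C/h(\ker f)$ have dimension at most $\alpha$. Then $\dim\coker(f+\lambda h)\leq\alpha$ for all $\lambda\in\CC$, and for all but finitely many $\lambda$,
\[
e_\alpha(\coker(f+\lambda h))\leq e_\alpha\big(C/(fN+h(\ker f))\big).
\]
\end{lemma}
\begin{proof}
Write $e=e_\alpha$. Let $T$ be the cokernel of $(f,h):N\to C\oplus C$, and let $b,a:C\to T$ come from the first and second summands respectively. Then $\ker a=h(\ker f)$ and $\coker a=\coker f$, so $\dim T\leq\alpha$. Moreover
\[
\coker(f+\lambda h)\simeq T/(a-\lambda b)C,\qquad C/(fN+h(\ker f))\simeq T/(aC+b(\ker a)).
\]
Regard $a$ and $b$ as maps on $D=C/(\ker a\cap\ker b)$, which embeds in $T\oplus T$. Inside $D$, put $K_\lambda=\ker(a-\lambda b)$ and $W=\ker a\cap b^{-1}(aD)$. Then
\[
e((a-\lambda b)D)=e(D)-e(K_\lambda),\qquad e(aD+b(\ker a))=e(D)-e(W).
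\]
So we must show that $e(K_\lambda)\leq e(W)$ for almost all $\lambda$.

For $n\geq2$, let $Z_n$ be the module of all $(x_1,\dots,x_n)\in D^n$ with $ax_j=bx_{j+1}$ for $j<n$. Filter it by the position $j$ of the last non-zero entry. For $1<j<n$ that entry lies in $W$, so
\[
e(Z_n)\leq(n-2)e(W)+2e(D).
\]
The rule $x\mapsto(x,\lambda x,\dots,\lambda^{n-1}x)$ maps $K_\lambda$ into $Z_n$. For distinct $\lambda_1,\dots,\lambda_n$, the resulting map $\bigoplus K_{\lambda_i}\to Z_n$ is injective, by Vandermonde's determinant. If $e(K_{\lambda_i})>e(W)$ for all $i$, it follows that $n\leq2e(D)$.
\end{proof}

\subsection{The Generation Theorem.}

\begin{thm}\label{thm:gen}
Let $H$ be a module and let $m\geq1$. For finitely many $i$, suppose given a surjection $\pi_i:H\to C_i$ onto a negligible module, a map $f_i:N_i\to C_i$, and a nowhere zero map $\phi_i:N_i\to\U^m$. Then there is a map $c:\U^m\to H$ such that every $f_i+\pi_ic\phi_i$ is surjective.
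\end{thm}
\begin{proof}
We prove the following statement by descending induction on $\alpha$.
\begin{quote}
$S(\alpha)$: for all such data, and every $H'\subset H$ with $\dim H/H'\leq\alpha$, there is a map $c:\U^m\to H'$ with $\dim\coker(f_i+\pi_ic\phi_i)\leq\alpha$ for all $i$.
\end{quote}
The statement $S(d)$ is trivial, and $S(-1)$ is the theorem.

Assume $S(\alpha)$ with $\alpha\geq0$, and let $\dim H/H'<\alpha$. Among the maps $c$ supplied by $S(\alpha)$, choose one which minimizes the sum of the $e_\alpha$ of the cokernels, and absorb it into the $f_i$. We must show that this sum is zero. Suppose that $e_\alpha(\coker f_1)>0$.

Put $K_i=\ker f_i$. The module $N_i/K_i$ is thin by Lemma \ref{lem:thin}, so $\phi_i|K_i$ is nowhere zero. Let $I$ be the two-sided ideal generated by the coordinates of the elements of $\phi_1(K_1)$. Every prime containing $I$ contains $J$. Hence $I$ contains a power of $J$, and $IC_1=C_1$. It follows that $C_1/\pi_1(IH')$ is a quotient of $I\otimes_\U(H/H')$, which has dimension less than $\alpha$ by \eqref{eq:ideal}.

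Now $IH'$ is the sum of the submodules $c_0\phi_1(K_1)$, as $c_0$ runs over the maps $\U^m\to H'$. So there is a $c_0$ for which the image of $\pi_1c_0\phi_1(K_1)$ in $\coker f_1$ has dimension $\alpha$.

Put $H''=H'\cap\pi_1^{-1}(f_1N_1)$, so that $\dim H/H''\leq\alpha$. Apply $S(\alpha)$ to $H''$ and to the new data $\pi_ic_0\phi_i:K_i\to C_i$ and $\phi_i|K_i$. We obtain $c_1:\U^m\to H''$ such that the maps $h_i=\pi_i(c_0+c_1)\phi_i$ satisfy $\dim C_i/h_i(K_i)\leq\alpha$ for all $i$. By the choice of $H''$, adding $c_1$ has not changed the image of $K_1$ in $\coker f_1$.

Lemma \ref{lem:pencil} now applies to every pair $f_i,h_i$. For general $\lambda$, replacing $f_i$ by $f_i+\lambda h_i$ increases no $e_\alpha(\coker f_i)$ and strictly decreases the first. Since $\lambda(c_0+c_1)$ has values in $H'$, this contradicts minimality.
\end{proof}

\section{The Classification of Projective Modules.}

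In this section a bar denotes reduction modulo $J$.

\subsection{Lifting Surjections.}

\begin{thm}\label{thm:lift}
Let $F$ be projective of rank greater than $n$. Every surjection $F\to\overline{\U}{}^n$ lifts to a surjection $F\to\U^n$.
\end{thm}
\begin{proof}
First let $n=1$. By Lemma \ref{lem:gp} with $N=\U$, there is a nowhere zero lift $v\in F^*$. Choose $p\in F$ with $v(p)\equiv1$ modulo $J$. By the same lemma with $N=v(F)$, we may change $p$ by an element of $JF$ so that $x=v(p)$ is nowhere zero. Then $C=\U/\U x$ is negligible, and $J\to C$ is surjective.

Let $\psi_1,\dots,\psi_m$ generate $p^\perp$. Since $\rk F\geq2$, Corollary \ref{cor:ker} shows that they define a nowhere zero map $F\to\U^m$. Theorem \ref{thm:gen}, with $H=J$, gives $j_1,\dots,j_m\in J$ such that $v'=v+\sum\psi_lj_l$ maps $F$ onto $C$. Also $v'(p)=x$. Hence $v'$ is a surjective lift.

For $n>1$, lift the last coordinate to a surjection $v_n$, and write $F=\ker v_n\oplus\U s$ with $v_n(s)=1$. The other coordinates map $\ker v_n$ onto $\overline{\U}{}^{n-1}$. Lift them on $\ker v_n$ by induction, and on $s$ arbitrarily.
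\end{proof}

\subsection{Transitivity.}

Elementary operations usually require a free summand. We cannot assume one, because the bundle $\overline{P}$ may be indecomposable. The simultaneous form of Theorem \ref{thm:gen} gets around this.

\begin{lemma}\label{lem:trans}
Let $P$ be projective of rank at least two, let $C$ be negligible, and let $f,f':P\to C$ be surjections. Then $f'=f\gamma$ for some $\gamma\in Aut(P)$ with $\overline{\gamma}=1$.
\end{lemma}
\begin{proof}
Write $f\sim f'$ for the conclusion; this is an equivalence relation on maps $P\to C$. There are two basic moves.
\begin{enumerate}
\item[(i)] If $\phi\in P^*$ and $g(\ker\phi)=C$, then $g\sim g+\phi c$ for all $c\in C$. Indeed, $JC=C$ gives $q\in J\ker\phi$ with $g(q)=c$, and we take $\gamma(x)=x+\phi(x)q$.
\item[(ii)] If $g(p)$ generates $C$, then $g\sim g+\sum\psi_lc_l$ for all $\psi_l\in p^\perp$ and $c_l\in C$. This follows by repeating (i), since the value at $p$ never changes.
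\end{enumerate}

Apply Theorem \ref{thm:gen} with $H=P$, the two surjections $f,f'$, the modules $N_i=\U$, and $\phi_i=1$, $f_i=0$. We get $p\in P$ such that $f(p)$ and $f'(p)$ each generate $C$.

We may take $p$ to be nowhere zero. To see this, put $P_0=\ker f\cap\ker f'$, so that $P/P_0$ is thin by Lemma \ref{lem:thin}. Lemma \ref{lem:gp} gives a nowhere zero $\phi_0\in P^*$, and then $\U/\phi_0(P_0)$ is thin. A second use of that lemma changes $p$ by an element of $P_0$ so that $\phi_0(p)$ is nowhere zero.

Write $f'-f=\sum_{i=1}^k\phi_ic_i$. We may assume that every $\phi_i(p)$ is nowhere zero. Indeed, for any $\phi\in P^*$, the right-handed Lemma \ref{lem:gp} gives $\chi\in P^*$ such that $\chi(p)$ and $(\phi+\chi)(p)$ are both nowhere zero, and $\phi=(\phi+\chi)-\chi$. Put $f_i=f+\sum_{l\leq i}\phi_lc_l$, so that $f_0=f$ and $f_k=f'$.

Let $\psi:P\to\U^m$ be given by generators of $p^\perp$, and let $\p\in\Pi$. By Corollary \ref{cor:ker}, the kernel of $\psi$ on $P(\p)$ is the line through $p$, while $\ker\phi_i$ spans a non-zero hyperplane not containing $p$. So $\psi|\ker\phi_i$ is nowhere zero. Theorem \ref{thm:gen}, with $H=C$ and $N_i=\ker\phi_i$, gives a single map $g=c\psi$ such that
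\[
(f_{i-1}+g)(\ker\phi_i)=C\qquad(1\leq i\leq k).
\]
Using (ii) at the two ends and (i) in between,
\[
f\sim f_0+g\sim f_1+g\sim\dots\sim f_k+g\sim f' . \qedhere
\]
\end{proof}

\subsection{Lifting Isomorphisms.}\label{ss:cancel}

\begin{thm}\label{thm:cancel}
Let $P,P',W$ be projective with $\rk P\geq2$, and let $\varphi:\overline{P'}\to\overline{P}$ be an isomorphism. If $\varphi\oplus1$ lifts to an isomorphism $P'\oplus W\to P\oplus W$, then $\varphi$ lifts to an isomorphism $P'\to P$.
\end{thm}
\begin{proof}
The trace ideal of $P$ lies in no prime, so $P$ is a generator. We may therefore enlarge $W$ to a sum of copies of $P$, and remove these one at a time. It suffices to prove the following: if $G=G_0\oplus P$ is projective and $\Phi:G'\oplus P\to G\oplus P$ is an isomorphism with $\overline{\Phi}=\varphi\oplus1$, then $\varphi$ lifts to an isomorphism $G'\to G$.

Write $pr_2\Phi^{-1}=(b_1,b_0):G\oplus P\to P$. This is a surjection with kernel $\Phi(G')$, and $\overline{b_1}=0$, $\overline{b_0}=1$. By Lemma \ref{lem:gp} with $N=b_1(G)$, and the projectivity of $P$, there is a map $h:P\to JG$ such that $b_0+b_1h$ has thin cokernel. Composing $\Phi$ with $(g,x)\mapsto(g-hx,x)$, we may assume that $C=\coker b_0$ is thin. Then $C$ is negligible because $\overline{b_0}=1$, and $b_0$ is injective because $0\in\Pi$.

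It follows that $pr_1\Phi$ maps $G'$ isomorphically onto the kernel of the surjection $G\to C$ induced by $b_1$. The projection $G\to P$ induces a second surjection $G\to C$. Its kernel is the image of the injective endomorphism $\beta=1\oplus b_0$ of $G$. By Lemma \ref{lem:trans}, some automorphism $\gamma$ of $G$ with $\overline{\gamma}=1$ carries the first kernel onto the second. So $\gamma\,pr_1\Phi|G'=\beta\Psi$ for an isomorphism $\Psi:G'\to G$. Since $\overline{\beta}=1$, we get $\overline{\Psi}=\varphi$.
\end{proof}

\subsection{Proof of the Main Theorem for Lie Algebroids.}

If $J_0=0$, then $\U=\cO_Y$ and $K_i(X)=K_i(Y)$, and there is nothing to prove. Assume $J_0\neq0$.

(1) Take $J=J_0$. Write $\xi=[F]-[\U^n]$ with $F$ projective, and with $n$ so large that $\overline{F}\simeq E\oplus\cO_Y^n$. By Theorem \ref{thm:lift}, the projection to $\cO_Y^n$ lifts to a surjection $F\to\U^n$. Its kernel lies in $\mathcal{M}(\xi,E)$. The same theorem and Lemma \ref{lem:delta}(2) show that $\delta(-,P)$ is surjective.

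(2) If $\delta(P'',P)=\delta(P',P)$, then $\delta(P'',P')=0$. Lemma \ref{lem:delta}(1) and Theorem \ref{thm:cancel} give $P''\simeq P'$.

(3) Choose $\Phi$ as in Lemma \ref{lem:delta}(1), and enlarge $W$ to a free module $\U^n$. The surjections $v_0=pr_2$ and $v_1=pr_2\Phi^{-1}$ from $P\oplus\U^n$ to $\U^n$ have kernels isomorphic to $P$ and $P'$, and they agree modulo $J_0$. Consider
\[
v=(1-t)v_0+tv_1:(P\oplus\U^n)[t]\to\U[t]^n .
\]
It is surjective modulo $J_0[t]$ and modulo $z=t^2-t$. Its cokernel $T$ therefore satisfies $T=zT=zJ_0T$, so $v$ is surjective modulo $zJ_0[t]$. Apply Theorem \ref{thm:lift} to $\U[t]$ and this ideal. We get a surjection which specializes to $v_0$ and $v_1$, and its kernel is the required family. \qed

\section{Examples and Applications.}

\subsection{Example: Differential Operators.}

Suppose the anchor vanishes nowhere, as for the ring $\mathcal{D}$ of differential operators on a variety of positive dimension. Then $Y$ is empty, and projective modules of rank at least two are classified by $K_0(X)$.

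The projective modules of rank one are the non-zero projective left ideals, up to isomorphism. Every class of rank one in $K_0(X)$ is the class of such an ideal. Two ideals are fibers of one projective $\U[t]$-module if and only if their classes agree; necessity holds because $K_0(\U[t])=K_0(X)$. So, in every dimension, projective ideals up to deformation over $\mathbb{A}^1$ correspond bijectively to classes of rank one in $K_0(X)$.

\subsection{Example: Logarithmic Differential Operators.}

Let $L=\mathcal{T}(-\log D)$ for a simple normal crossing divisor $D$. The isotropy is abelian, and $Y$ is a disjoint union of affine spaces, one for each zero-dimensional stratum of $D$. So $E$ is trivial and $G(E)=0$. The classification is again by $K_0(X)$, although $\U$ is no longer simple.

\subsection{Example: Polynomial Vector Fields.}

Let $Z\subset\mathbb{A}^N$ be any closed subvariety, with equations $f_1,\dots,f_k$. The vector field $\sum f_j\partial_{y_j}$ on $\mathbb{A}^{N+k}$ defines an Ore extension $\U$ of a polynomial ring, with $Y=Z\times\mathbb{A}^{k+1}$. Thus every stably trivial bundle on every affine variety is the restriction of a stably free module over such an Ore extension.

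\subsection{Non-Examples.}

There are two things that we do not prove. First, we do not classify ideals up to isomorphism. In rank one, $\delta$ is far from injective: for the first Weyl algebra, the only fiber is the union of all the Calogero--Moser spaces \cite{BW}. Second, we do not treat non-solvable isotropy. The enveloping algebra of $\mathfrak{sl}_2$ violates (P1), and it has finite-dimensional simple modules which $Y$ does not see.

\subsection{Application: Quantum Polynomial Rings.}

Fix $r\geq2$, and let $R=\CC[x_1,\dots,x_{2r+1}]/(\sum x_i^2)$. Its spectrum is a cone, so topology detects nothing in $K_1(R)$ beyond the constants. The classes we need come from the singularity.

\begin{lemma}\label{lem:cone}
The cokernel of $GL_r(R)\to K_1(R)$ is uncountable.
\end{lemma}
\begin{proof}
Let $V\subset\mathbb{P}=\mathbb{P}^{2r}$ be the smooth quadric $Proj(R)$. By \cite[\S\S1--2]{CHWW}, the group $K_1(R)/K_1(\CC)$ is a rational vector space. It is the direct sum of the weight spaces $K_1^{(i)}$, on which the Adams operation $\psi^k$ acts by $k^i$, and
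\[
K_1^{(i)}\simeq\bigoplus_{t\geq1}H^{i-2}(V,\Omega^{i-1}_{V/\mathbb{Q}}(t))\qquad(i\geq3).
\]
We show that $K_1^{(r+1)}$ is uncountable and that $GL_r(R)$ projects to zero in it.

Since $V$ is defined over $\mathbb{Q}$, the sheaf $\Omega^r_V=\Omega^r_{V/\CC}$ is a summand of $\Omega^r_{V/\mathbb{Q}}$. So $H^{r-1}(V,\Omega_V^r(1))$ is a summand of $K_1^{(r+1)}$. For $0\leq j<r$, consider the sequence
\[
0\to\Omega_V^{r-j-1}(-1-2j)\to\Omega_{\mathbb{P}}^{r-j}(1-2j)|_V\to\Omega_V^{r-j}(1-2j)\to0 .
\]
By Bott's formula, $H^{r+j}(\mathbb{P},\Omega^{r-j}_{\mathbb{P}}(1-2j))$ and $H^{r+j+1}(\mathbb{P},\Omega^{r-j}_{\mathbb{P}}(-1-2j))$ vanish. (The twists are odd, and the one group of top degree is dual to $H^0(\mathcal{T}_{\mathbb{P}}(-2))=0$.) So the middle term has no $H^{r+j}$. The connecting maps then compose to a surjection
\[
H^{r-1}(V,\Omega_V^r(1))\to H^{2r-1}(V,\cO_V(1-2r))=H^{2r-1}(V,\omega_V)=\CC .
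\]

Now let $g\in GL_r(R)$, and let $\mathfrak{i}$ be the augmentation ideal of the representation ring of $GL_r$. The additive map $\mathfrak{i}\to K_1(R)$ given by $[\rho]-\dim\rho\mapsto[\rho(g)]$ commutes with the Adams operations, by their construction \cite{So}. It kills $\mathfrak{i}^2$, because
\[
[\rho(g)\otimes\rho'(g)]=\dim\rho'\cdot[\rho(g)]+\dim\rho\cdot[\rho'(g)].
\]
The space $(\mathfrak{i}/\mathfrak{i}^2)\otimes\mathbb{Q}$ has as a basis the first $r$ power sums of the Chern roots, on which $\psi^k$ acts by $k,\dots,k^r$. So $[g]$ has no component of weight $r+1$.
\end{proof}

\begin{proof}[Proof of the Main Theorem for Quantum Polynomial Rings]
The first algebra is $\U$ for a Lie algebroid of rank one on $X=\mathbb{A}^{2r+2}$, and $\cO_Y=R[y,\theta]$. Here $K_1(X)=\CC^\times$. Setting $y=\theta=0$ maps $G(\cO_Y^s)$ onto the cokernel in Lemma \ref{lem:cone}, for every $s\leq r$. Part (1) of the Main Theorem for Lie algebroids gives the result.

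Let $A$ be the second algebra, and put $q=\sum x_i^2$ and $w=uv-vu$. Then
\[
w=(\zeta-1)vu+q,\qquad\zeta w=(\zeta-1)uv+q .
\]
Hence $uw=\zeta wu$ and $wv=\zeta vw$, so $w$ is normal. The quotient $\overline{A}=A/wA$ is $\CC[x,u,v]/((1-\zeta)uv-q)\simeq R$. Quillen's theorem gives $K_1(A)=\CC^\times$. By Lemmas \ref{lem:delta}(2) and \ref{lem:cone}, it suffices to lift every surjection $A^{s+n}\to\overline{A}{}^n$ to a surjection onto $A^n$. Here a count of dimensions replaces Theorem \ref{thm:lift}.

The subring $\CC[x,u^m,v^m]$ is central of dimension $2r+1$, and $A$ is spanned over it by the $m^2$ monomials $v^iu^j$ with $0\leq i,j<m$. So simple modules have dimension at most $m$. Let $S$ be a simple module with $wS\neq0$, so that $w$ is invertible on $S$. The operators $uv$ and $vu$ have the same characteristic polynomial, so the displayed formulas give $\det w=\det(\zeta w)$. Hence $\dim S=m$. It follows that there is at most one such $S$ over each point of $Spec\,\CC[x,u^m,v^m]$, and that the elements $wv^iu^j$ span $End_\CC(S)$. In particular, the variety of irreducible representations $\rho:A\to M_m(\CC)$ with $\rho(w)\neq0$ has dimension at most $(2r+1)+(m^2-1)$.

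Let $a$ be an $(s+n)\times n$ matrix lifting the given surjection. Let $\mathcal{H}$ be the vector space of matrices of that size with entries in the span of the $wv^iu^j$. If $h\in\mathcal{H}$ and $a+h$ is not surjective, its cokernel has a simple quotient, which is not killed by $w$. So $\rho(a+h)\sigma=0$ for some $\rho$ as above and some non-zero $\sigma\in\CC^{nm}$. For fixed $\rho$ and $\sigma$, this imposes $(s+n)m$ independent linear conditions on $h$. The triples $(\rho,[\sigma],h)$ therefore form a variety of dimension at most
\[
(2r+1)+(m^2-1)+(nm-1)+\dim\mathcal{H}-(s+n)m .
\]
The group $PGL_m$ acts freely on it, preserving $h$. So its image in $\mathcal{H}$ has dimension at most $\dim\mathcal{H}+2r-sm<\dim\mathcal{H}$, and $a+h$ is surjective for general $h$.
\end{proof}

\appendix

\section{Prime Ideals.}

We adapt to Lie algebroids the classical arguments for solvable Lie algebras. Three standard results are used.
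\begin{itemize}
\item In a noetherian $\mathbb{Q}$-algebra, the primes minimal over an ideal stable under a derivation are themselves stable \cite[3.3.3]{Di}.
\item For a finite-dimensional solvable Lie algebra over a field of characteristic zero, every prime quotient of the enveloping algebra is a domain \cite[3.7.2]{Di}.
\item A ring generated by a noetherian subring $S$ and elements $\theta_1,\dots,\theta_k$, with $[\theta_i,S]\subset S$ and $[\theta_i,\theta_j]\in S+\sum S\theta_l$, is noetherian \cite[1.6.14]{MR}.
\end{itemize}
The arguments below are left-right symmetric.

\subsection{Prime Quotients are Domains.}

\begin{proof}[Proof of (P1)]
Let $\q$ be prime, and put $B=\U/\q$ and $\q_0=\q\cap\cO_X$. The ideal $\q_0$ is $L$-stable, and hence so is each prime $\mathfrak{a}$ minimal over it. Thus $\mathfrak{a}\U=\U\mathfrak{a}$. A product of these ideals lies in $\q$, so one of them does, and $\q_0$ is prime.

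Let $K$ be the fraction field of $\cO_X/\q_0$. Functions act locally ad-nilpotently, so the non-zero elements of $\cO_X/\q_0$ form an Ore set in $\U/\q_0\U$. The localization $\U_K$ is the enveloping algebra of $K\otimes_XL$, and $B$ embeds in a prime quotient $\U_K/\q_K$.

Let $\mathfrak{k}$ be the kernel of the anchor on $K\otimes_XL$. It is a Lie algebra over $K$. It specializes to $\mathfrak{g}_x$ at a general point $x$ of the zero set of $\q_0$, so it is solvable. Choose a basis $\partial_1,\dots,\partial_l$ of a complement to $\mathfrak{k}$, and elements $x_1,\dots,x_l\in K$, with $[\partial_i,x_j]=\delta_{ij}$. By the PBW theorem, $\U_K=\bigoplus_\beta U(\mathfrak{k})\partial^\beta$. Commutators with the $x_j$ differentiate the monomials $\partial^\beta$, so every ideal $I$ of $\U_K$ satisfies
\begin{equation}\label{eq:coeff}
I=\bigoplus_\beta\,(I\cap U(\mathfrak{k}))\,\partial^\beta .
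\end{equation}
The ideal $\q'=\q_K\cap U(\mathfrak{k})$ is stable under the $ad\,\partial_i$. It is prime by the argument used for $\q_0$, so $U(\mathfrak{k})/\q'$ is a domain. Filter $\U_K/\q_K$ by the order in the $\partial_i$. By \eqref{eq:coeff}, the associated graded ring is a polynomial ring over $U(\mathfrak{k})/\q'$. Hence $B$ is a domain.
\end{proof}

\subsection{The Second Layer Condition.}

\begin{proof}[Proof of (P2)]
Let $M$ be the module and $N$ the essential submodule. Since $N$ has annihilator $\p$, we have $\q\subset\p$. Suppose that $\p\neq\q$. Keep the notation of the last proof, and regard $\p$ as a non-zero ideal of $B$.

Let $0=L_0\subset\dots\subset L_s$ be the derived series, in increasing order, of the kernel of the anchor on $L/\q_0L$. Thus $[L_i,L_i]\subset L_{i-1}$ and $[L,L_i]\subset L_i$. Let $R_i\subset B$ be the subring generated by $\cO_X/\q_0$ and $L_i$. It is a noetherian domain, stable under $ad\,L$. By \eqref{eq:coeff}, $\p\cap R_s\neq0$. Let $i$ be least with $\p\cap R_i\neq0$.

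If $i=0$, put $B'=B$ and $R'=R_0$. If $i>0$, let $D\subset Q_\q$ be the division ring of fractions of $R_{i-1}$. It is stable under $ad\,L$, so $B'=DB=BD$ is a ring, namely the Ore localization of $B$ at $R_{i-1}\setminus0$. In this case put $R'=DR_i$. In both cases $\p'=B'\p$ is a proper ideal of $B'$.

We claim that the intersection $\mathfrak{c}$ of $\p'$ with the center of $R'$ is non-zero. This is clear if $i=0$. Otherwise $R'$ is spanned over $D$ by the ordered monomials in generators $\theta_j$ of $L_i$. Order these monomials by degree and then lexicographically. Choose a non-zero element of $\p'\cap R'$, and an expression for it, with the smallest possible leading monomial. Scale it to have leading coefficient $1$. Since $[\theta_j,D]\subset D$ and $[\theta_j,\theta_k]\in D$, its commutators with $D$ and with the $\theta_j$ involve only smaller monomials. They therefore vanish, which proves the claim.

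The set $\mathfrak{c}$ is stable under $ad\,L$, so $I=\mathfrak{c}B'=B'\mathfrak{c}$ is a non-zero ideal contained in $\p'$. The ring $R'[\mathfrak{c}t]$ is generated over $R'$ by finitely many central elements, so it is noetherian. The Rees ring $\bigoplus I^nt^n$ is obtained from it by adjoining generators of $L$, so it is noetherian too. Hence the Artin--Rees lemma holds for $I$.

The elements inverted in $B'$ lie outside $\p$. They act injectively on $N$, and hence on its essential extension $M$. So $M$ embeds in $M'=B'\otimes_BM$, in which $N'=B'N$ is essential and is killed by $\p'$. For large $n$ we have $I^nM'\cap N'\subset IN'=0$, and therefore $I^nM'=0$. The non-zero ideal $I^n\cap B$ then kills $M$, although $M$ is faithful over $B$.
\end{proof}

\subsection{The Centers of the Division Rings.}

\begin{proof}[Proof of (P3)]
Let $z_1,\dots,z_k\in Z_\p$ be algebraically independent. Choose a non-zero $c\in\U/\p$ with all $cz_i\in\U/\p$, and let $V$ be the span of $c$ and the $cz_i$. Then $V^n$ contains the independent elements $c^nz^\beta$ with $|\beta|\leq n$. So $k$ is at most the Gelfand--Kirillov dimension of $\U/\p$, which is at most $d$.

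By localization, the primes $\fP$ of $\U[t_1,\dots,t_k]$ over $\p$ correspond to the primes of $Q_\p[t_1,\dots,t_k]$. Since $Q_\p$ is central simple over $Z_\p$, these correspond to the primes $\mathfrak{r}$ of $Z_\p[t_1,\dots,t_k]$. Thus $Q_\p\otimes_{Z_\p}(Z_\p[t]/\mathfrak{r})$ is a localization of $\U[t]/\fP$. This gives the description of $Q_\fP$.

By (P1) for $\U[t]$, this tensor product is always a domain. If $a\in\U/\p$ is algebraic over $Z_\p$, take one variable, and let $\mathfrak{r}$ be generated by the minimal polynomial of $a$. Then the subring $Z_\p(a)\otimes_{Z_\p}Z_\p(a)$ is a domain, which forces $a\in Z_\p$.
\end{proof}

\end{document}
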